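\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]
\newcommand{\T}{\mathcal T}
\newcommand{\hT}{\widehat{\mathcal T}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\sA}{\mathsf A}
\newcommand{\sL}{\mathsf L}
\newcommand{\bff}{\mathbf f}
\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}

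\title[The optimal outer energy scale]{The optimal outer energy scale at finite-time singularities of harmonic map flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the outer energy scale at a finite-time singularity of two-dimensional harmonic map heat flow is $O((T-t)/|\ln(T-t)|^2)$ in two settings. The first is that of almost-holomorphic flows into compact K\"ahler manifolds with nonnegative holomorphic bisectional curvature, where He--Li--Song obtained $O((T-t)/\sqrt{|\ln(T-t)|})$. The second is that of arbitrary flows into the round two-sphere, with no assumption of symmetry, smallness or orientation. The rate is attained by the solutions of Rapha\"el--Schweyer. The proof rests on a monotonicity formula that detects the exact logarithmic correction. For the sphere we also prove a \L ojasiewicz inequality with exponent greater than one for all maps $S^2\to S^2$ of bounded energy.
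\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Harmonic map heat flow on a surface becomes singular only by concentrating energy in harmonic spheres \cite{Str85}, and this can happen at a finite time $T$ \cite{CDY}. The concentration takes place at a scale $\lambda(t)=o(\sqrt{T-t})$. For general smooth targets, Topping \cite{TopW} showed that the exponent $1/2$ cannot be raised. For the round sphere a much smaller scale is expected. The formal analysis of van den Berg--Hulshof--King \cite{BHK} identifies
\[
\lambda_*(t):=\frac{T-t}{|\ln(T-t)|^2}
\]
as the generic rate, all other predicted rates being faster. Solutions concentrating at a scale comparable to $\lambda_*$ were constructed by Rapha\"el--Schweyer \cite{RS} and D\'avila--del Pino--Wei \cite{DPW}.

Upper bounds valid for every solution have remained weaker. In the corotational class, Angenent--Hulshof--Matano \cite{AHM} proved $\lambda=o(T-t)$. The recent work of Kim \cite{Kim} excludes bubble trees in that class but leaves the law of the scale open. Without symmetry, Waldron \cite{W2} proved that the body map is continuous for flows from $\R^2$ to $S^2$. Rupflin--Waldron--Woodward \cite{RWW} proved the same for analytic targets when a single bubble forms. We know of no bound $\lambda=O((T-t)^\theta)$ with $\theta>1/2$ for general flows into $S^2$. The strongest quantitative results concern almost-holomorphic flows, and we recall them next.

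\subsection{Settings and known results}

Let $(\Sigma,g)$ be an oriented Riemannian surface and $(N,h)$ a compact Riemannian manifold. We write $e=\frac12|du|^2$, $E(u;U)=\int_Ue\,dV$, $S=u^*h-eg$ and $\T=\operatorname{tr}_g\nabla du$.

Our arguments are local. A \emph{local flow near $p$} is a smooth solution of $\partial_tu=\T(u)$ on $\mathbb D\times[0,T)$, where $\mathbb D\subset\Sigma$ is a disk about $p$ and $T<\infty$, such that
\[
E_0:=\sup_{t<T}E(u(t);\mathbb D)<\infty,\qquad \int_0^T\!\!\int_{\mathbb D}|\partial_tu|^2<\infty .
\]
A flow on a closed surface restricts to a local flow near every point. By the local energy inequality, the measures $e(u(t))\,dV$ converge weakly as $t\uparrow T$. We denote by $\Theta_p$ the mass of the limit at $p$. The outer energy scale of Song--Waldron \cite{SW} is
\[
\lambda_{\varepsilon,R,p}(t)=\inf\Big\{\lambda\in[0,R]:\ \sup_{\lambda<r<R}E\big(u(t);B_r(p)\setminus B_{r/2}(p)\big)<\varepsilon\Big\}.
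\]
When $N$ is K\"ahler we split $du=\Phi+\Psi$, with $\Phi=\frac12(du+J\circ du\circ j)$, and consider the hypothesis
\begin{equation}\tag{H}\label{H}
\sup_{\mathbb D\times[0,T)}|\Phi(u)|<\infty .
\end{equation}

\begin{thmA}[He--Li--Song {\cite[Theorem 1.1]{HLS}}]
Let $\Sigma$ be closed, and let $N$ be a compact K\"ahler manifold with nonnegative holomorphic bisectional curvature. If $\Phi(u)$ is bounded on $\Sigma\times[0,T)$, then for each singular point $p$, each $\varepsilon>0$ and all small $R$,
\[
\lambda_{\varepsilon,R,p}(t)=O\big((T-t)/\sqrt{|\ln(T-t)|}\big).
\]
\end{thmA}

This improved the bound $O(T-t)$ of \cite{SW}. By \cite[Corollary 1.6]{HLS}, $\Phi$ is bounded whenever the initial antiholomorphic energy is less than $4\pi/H_*$, where $H_*>0$ is the maximum of the holomorphic sectional curvature.

\subsection{Main results}

Our first theorem gives the optimal rate under the assumptions of Theorem A.

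\begin{theorem}\label{thm:kahler}
Let $N$ be a compact K\"ahler manifold with nonnegative holomorphic bisectional curvature, and let $u$ be a local flow near $p$ satisfying \eqref{H}. There is a constant $C$, depending on $u$, such that
\begin{equation}\label{eq:main}
\liminf_{t\uparrow T}E\big(u(t);B_{K\lambda_*(t)}(p)\big)\ge\Theta_p-CK^{-2}\qquad\text{for all }K\ge1 .
\end{equation}
Consequently, for every $\varepsilon>0$ and all sufficiently small $R>0$,
\begin{equation}\label{eq:rate}
\lambda_{\varepsilon,R,p}(t)=O\!\left(\frac{T-t}{|\ln(T-t)|^2}\right)\qquad(t\uparrow T).
\end{equation}
\end{theorem}

For the round sphere, hypothesis \eqref{H} can be removed. In particular, any number of bubbles is allowed, and they may have both orientations.

\begin{theorem}\label{thm:sphere}
Every local flow into the round sphere $S^2$ satisfies \eqref{eq:main} and \eqref{eq:rate}.
\end{theorem}

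\begin{corollary}\label{cor:holder}
The body map $u_T=\lim_{t\uparrow T}u(t)$ of a local flow into $S^2$ is of class $C^\alpha$ near $p$ for every $\alpha<1$.
\end{corollary}

\begin{remark}
The solutions of \cite{RS} on $\R^2$ concentrate at scale $(c+o(1))\lambda_*$ with $c>0$. They are local flows into $S^2$. Their antiholomorphic energy is small, so they satisfy \eqref{H} near the origin by \cite[Theorem 3.5]{SW}. Thus \eqref{eq:rate} is optimal in both theorems. We do not construct examples on closed surfaces or classify the faster rates, and we make no claim for other targets in the absence of \eqref{H}.
\end{remark}

The additional input for Theorem \ref{thm:sphere} is the following inequality.

\begin{theorem}\label{thm:loj}
For each $E_0$ there are $\gamma_0>0$ and $C$ such that every smooth map $v:S^2\to S^2\subset\R^3$ with $E(v)\le E_0$ satisfies
\[
\dist\big(E(v),4\pi\mathbb Z\big)+\Big|\int_{S^2}e(v)\,v\Big|\le C\|\T(v)\|_{L^2}^{1+\gamma_0}.
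\]
\end{theorem}

Topping \cite{TopA} obtained the energy estimate with exponent $2$ under hypotheses on the bubble tree. Waldron \cite{W1} obtained exponent $1$ in general, and an exponent greater than $1$ unless $v$ is nearly constant on an open set. Theorem \ref{thm:loj} removes that exception. We follow Waldron in combining Topping's repulsion estimate with polynomial lower bounds for the energy density, but we obtain these bounds without a bubble-tree induction.

\medskip
We briefly describe the proof of \eqref{eq:main}. Put $s=|\ln(T-t)|$. Seen from the parabolic scale, the bubbles act as a dipole source in a linear heat equation. This is the picture behind \cite{BHK,DPW}. We correct Struwe's monotone quantity \cite{Str88} to a functional $\cE$ which agrees with a Giga--Kohn energy \cite{GK} far from the bubbles and involves the second moment of the energy near them. Up to lower-order terms,
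\[
\cE=\tfrac\pi4s|P|^2,\qquad \cE'+\cE\le-\tfrac{3\pi}4|P|^2,
\]
where $P$ is the dipole moment. Hence $e^s\cE=O(s^{-3})$, which corresponds to the rate $\lambda_*$. The target enters only through a quantization property \eqref{Q} and a scale estimate \eqref{K}. The use of a Gaussian-weighted \L ojasiewicz inequality at a finite-time singularity is due to Waldron \cite{W2}. The estimate \eqref{K} is a logarithmic sharpening of \cite[Proposition 3.1]{HLS}.

Section \ref{sec:prelim} fixes notation and states \eqref{Q}. Section \ref{sec:decay} deduces power decay from it, and Section \ref{sec:mono} proves \eqref{eq:main} assuming \eqref{Q} and \eqref{K}. These two properties are verified for K\"ahler targets in Section \ref{sec:kahler} and for the sphere in Section \ref{sec:sphere}. Appendix \ref{app} contains two elliptic estimates.

\section{Preliminaries and analytic inputs}\label{sec:prelim}

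Fix an isometric embedding $N\subset\R^m$. Choose a conformal coordinate $x$ centered at $p$ in which $g=a(x)|dx|^2$ with $a=1+O(|x|^2)$. From now on $e$, $S$, $\T$, derivatives and integrals are Euclidean unless stated otherwise. Disks $B_r$ are centered at the origin, and $U_r=B_r\setminus\overline{B_{r/2}}$. We put
\[
[f]_r=\sup_{U_r}|f|+\|\nabla f\|_{L^2(U_r)}+r\|\nabla^2f\|_{L^2(U_r)} .
\]
Fix a smooth nonincreasing $\zeta$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$, and let $\zeta_\rho=\zeta(|\cdot|/\rho)$. Inside integrals, $r$ is the distance to the origin, $v_r$ is the radial derivative, and $S_{rr}=|v_r|^2-e$.

We use two standard $\varepsilon$-regularity results, with a small constant $\varepsilon_0=\varepsilon_0(N)$. If $v$ has energy at most $3\varepsilon_0$ on $\hat U=B_{2r}\setminus B_{r/4}$, then \cite[Lemma 2.1]{DT}
\begin{equation}\label{eq:epsreg}
\inf_{c\in\R^m}[v-c]_r\le C\big(\|\nabla v\|_{L^2(\hat U)}+r\|\T\|_{L^2(\hat U)}\big).
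\end{equation}
If a flow has energy at most $\varepsilon\le\varepsilon_0$ on $B_r(x)$ throughout $[t-r^2,t]$, then $|\nabla u(x,t)|\le C\sqrt\varepsilon/r$ \cite[Theorem 3.4]{SW}.

\subsection{Self-similar variables}

Set
\[
s=-\ln(T-t),\qquad y=e^{s/2}x,\qquad v(y,s)=u(x,t),\qquad G=\zeta_s^2\,e^{-|y|^2/4}.
\]
All statements concern large $s$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(G\,dy)$, and a prime denotes $d/ds$. Derivatives of $\zeta_s$ cause errors of size $O(e^{-s^2/50}(1+\|v_s\|))$. These are smaller than all other errors below, and we omit them. Define
\[
\hT=\T(v)-\tfrac12rv_r,\quad \Theta=\int eG,\quad I=\int r^2eG,\quad \sigma^2=\|v_s\|^2+e^{-s},\quad \cL=\Delta-\tfrac12r\partial_r .
\]
Since $S$ is trace-free and $\operatorname{div}S=\T\cdot\nabla v$, a radial function $\psi$ satisfies the Pohozaev identities
\begin{equation}\label{eq:poho}
\int\psi\,\T\cdot rv_r=-\int r\psi_rS_{rr},\qquad
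\langle\hT,\psi\, rv_r\rangle=-\int\big(r\psi_rS_{rr}+\tfrac12\psi r^2e\big)G,
\end{equation}
where $\psi$ has compact support in the first one.

\begin{lemma}\label{lem:basic}
Every local flow satisfies
\begin{equation}\label{eq:basic}
\|\hT-v_s\|\le Ce^{-s/3}\sigma,\qquad \Theta'=-\|v_s\|^2+O(e^{-s/3}\sigma^2),\qquad I+\|\T\|^2\le C\sigma^2 .
\end{equation}
Moreover, $\sigma^2$ is integrable and $F:=\Theta-\Theta_p\to0$.
\end{lemma}

\begin{proof}
The flow equation is $\T=a(v_s+\frac12rv_r)$, and $|a-1|\le Cs^2e^{-s}$ on the support of $G$. Hence $\|\hT-v_s\|\le Cs^2e^{-s}(\|v_s\|+s)$, which gives the first estimate. The second follows from $\Theta'=-\langle v_s,\hT\rangle$. Taking $\psi=1$ in \eqref{eq:poho} gives $\frac12I\le\|\hT\|\sqrt{2I}$, as in \cite[Lemma 2.1]{W2}. This proves the third.

Since $\Theta\ge0$, it follows that $\sigma^2$ is integrable and that $\Theta$ converges. The local energy inequality on $[t,T)$, with the fixed cutoff $\zeta_{\sqrt{T-t}}$, shows that $\int\zeta_1e(v(s))\to\Theta_p$. This integral differs from $\Theta$ by $O(I)$, and $I\to0$ along a sequence. So the limit of $\Theta$ is $\Theta_p$.
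\end{proof}

\subsection{The dipole expansion on the neck}

For a map $v$ and a point $q\in N$, put
\[
w=v-q,\quad \mu=\tfrac12|w|^2,\quad V=w^\top,\quad Y=V+rv_r,\quad \sA=\Delta v-\T,\quad k=-w\cdot\sA,
\]
where $\top$ is the projection onto $T_vN$. Then $|\sA|\le Ce$, $|w-V|\le C|w|^2$ and $|k|\le C|w|^2e$. We also have
\begin{equation}\label{eq:lapmu}
\Delta\mu=2e-k+\T\cdot V .
\end{equation}
We call $(v,q)$ \emph{$\kappa$-admissible} if $E(v;B_8)\le E_0$ and
\[
\|\T\|_{L^2(B_8)}^2+\int_{B_8}r^2e+\inf_{\partial B_1}|w|^2\le\kappa^2 .
\]
Here $\kappa$ is always small, and $\sL=\ln(1/\kappa)$. Let $n$ be the Newtonian potential of $\sA\mathbf 1_{B_4}$, and define
\[
M=\frac1{2\pi}\int_{B_4}\sA,\qquad P_i=\frac1{2\pi}\int_{B_4}y_i\sA,\qquad w_P=-\frac{P_1y_1+P_2y_2}{|y|^2},\qquad |P|^2=|P_1|^2+|P_2|^2 .
\]
The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:neck}
Let $(v,q)$ be $\kappa$-admissible. Let $\kappa^{3/2}\le\ell\le2\kappa/\sqrt{\varepsilon_0}$ be such that $E(v;U_r)\le\varepsilon_0$ for $\ell\le r\le8$. Then $\|w-n\|_{W^{2,2}(B_2)}+|M|\le C\kappa$ and $|P|\le C\ell$. Moreover,
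\[
\big[n-M\ln|y|-w_P\big]_r\le C(\ell/r)^{4/3}\qquad(8\ell\le r\le2).
\]
\end{lemma}

The choice $\ell=2\kappa/\sqrt{\varepsilon_0}$ is always permitted. Since $w_P+r\partial_rw_P=0$, the lemma gives, for $8\ell\le r\le2$,
\begin{equation}\label{eq:neck}
\begin{gathered}
[w]_r\le C\kappa/r,\qquad \|\nabla v\|_{L^2(U_r)}\le C(\ell/r+\kappa),\\
[w-w_P]_r+r^{-1}\|Y\|_{L^2(U_r)}\le C\big((\ell/r)^{4/3}+\kappa\sL\big).
\end{gathered}
\end{equation}
The last bound is $C\kappa\sL$ when $r\ge\kappa^{1/8}$.

\subsection{The quantization property}

By \eqref{eq:poho} and \eqref{eq:lapmu}, the \emph{renormalized energy} has the two expressions
\begin{equation}\label{eq:renorm}
\cF_\rho:=\int\zeta_\rho e+\frac12\int(\partial_r\zeta_\rho)(\mu_r+rS_{rr})=\frac12\int\zeta_\rho\,(k-\T\cdot Y).
\end{equation}
We write $O_*$ for $O(\kappa^{2+\gamma})$. The exponent $\gamma>0$ depends only on $N$ and $E_0$, and it will be decreased finitely many times.

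A local flow \emph{has property} \eqref{Q} if there is a finite set $\Lambda\subset\R$ such that
\begin{equation}\tag{Q}\label{Q}
|M|\le C\kappa^{1+\gamma},\qquad \dist(\cF_\rho,\Lambda)=O_*
\end{equation}
whenever $(v(s),q)$ is $\kappa$-admissible, $\kappa\ge e^{-s/2}$ and $\kappa^{1/8}\le\rho\le\kappa^{1/10}$. It \emph{has property} \eqref{B} if, under the same conditions,
\begin{equation}\tag{B}\label{B}
\int\zeta_\rho\,\T\cdot Y=O_* .
\end{equation}
If also $I\le C\kappa^2$, then $\cF_\rho=\Theta+O(\kappa^2/\rho^2)$. Since $\Lambda$ is finite, \eqref{Q} then yields, for large $s$ and small $\kappa$,
\begin{equation}\label{eq:Qtheta}
\cF_\rho=\Theta_p+O_* .
\end{equation}

\section{Power decay at the parabolic scale}\label{sec:decay}

In this section we assume \eqref{Q}. We first prove a weighted \L ojasiewicz inequality with the optimal exponent and constant.

\begin{lemma}\label{lem:sharploj}
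As $s\to\infty$, we have $F\le\|v_s\|^2+o(\sigma^2)$.
\end{lemma}

\begin{proof}
Suppose that $F\ge\|v_s\|^2+\theta\sigma^2$ along a sequence $s_j\to\infty$, with $\theta>0$. Then $\sigma\to0$, and we may assume $\|v_s\|/\sigma\to b$. Take $q=v((1,0),s_j)$. By \eqref{eq:basic}, $(v,q)$ is $\kappa$-admissible with $\kappa=C\sigma$.

By \eqref{eq:epsreg} and \eqref{eq:basic}, a subsequence of $w/\sigma$ converges in $W^{1,2}_{\rm loc}(\R^2\setminus\{0\})$ to a function $\bar w$. In the Gaussian norm it satisfies $\|r\nabla\bar w\|<\infty$ and $\|\cL\bar w\|\le b$. By Lemma \ref{lem:neck} and the bound for $M$ in \eqref{Q}, $\bar w$ is the sum of a $W^{2,2}$ function and a dipole on $B_2$. The dipole vanishes because $\|r\nabla\bar w\|<\infty$. The first positive eigenvalue of $-\cL$ is $1/2$, so
\[
\tfrac12\|\nabla\bar w\|^2\le\|\cL\bar w\|^2\le b^2 .
\]

Fix a small $r_0$ and let $\rho=\kappa^{1/8}$. Lemma \ref{lem:neck} and \eqref{Q} give $\|Y\|_{L^2(B_{2r_0}\setminus B_\rho)}\le Cr_0\sigma+o(\sigma)$. The second expression in \eqref{eq:renorm}, together with \eqref{eq:Qtheta}, then gives $\cF_{r_0}\le\Theta_p+Cr_0\sigma^2+o(\sigma^2)$. By the first expression and $G\le1$,
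\[
F\le\int(1-\zeta_{r_0})eG+C\int_{U_{2r_0}}\big(e+r_0^{-1}|w||\nabla v|\big)+Cr_0\sigma^2+o(\sigma^2).
\]
Divide by $\sigma^2$ and let $j\to\infty$, using $\int_{r>R}eG\le I/R^2$ for the tail. Then let $r_0\to0$. The second integral disappears because $\bar w\in W^{2,2}(B_2)$. We obtain $\limsup F/\sigma^2\le b^2$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:decay}
There is $q\in N$ such that, for every $\alpha\in(0,1)$ and with $w=v-q$,
\begin{equation}\label{eq:decay}
\int_s^\infty\sigma^2+|F|+I+\|w\|^2+\sup_{1/2\le|y|\le2s}\big(|w|^2+|\nabla v|^2\big)\le C_\alpha e^{-\alpha s}.
\end{equation}
Moreover, $|\nabla u(x,t)|\le C_\alpha|x|^{\alpha-1}$ whenever $|x|$ is small and $|x|\ge\frac12\sqrt{T-t}$.
\end{proposition}

\begin{proof}
Since $\alpha<1$ is arbitrary, we may absorb logarithmic factors. By Lemmas \ref{lem:basic} and \ref{lem:sharploj},
\[
(1+o(1))\int_s^\infty\sigma^2=F+e^{-s}\le(1+o(1))\sigma^2 .
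\]
This proves the bounds for $\int_s^\infty\sigma^2$ and $F$.

Let $R$ be small, $t\in[T-R^2/4,T)$ and $T'=T+R^2$. Let $G_{T'}$ and $\Theta_{T'}$ be the weight and the weighted energy defined with $T'$ in place of $T$, viewed as functions of $(x,t)$ and of $t$. Put $l=\ln(1/R)$. Since $I\le C\sigma^2$, there is a time $t_1$ with $l^2R^2\le T-t_1\le3l^2R^2$ at which $I\le C(T-t_1)^\alpha$. At that time $G_{T'}\le(1+C|y|^2)G$ for $|y|\le s(t_1)$, and $G_{T'}$ is negligible elsewhere. The second estimate in \eqref{eq:basic} also holds for $\Theta_{T'}$, so
\[
\Theta_{T'}(t)\le\Theta_{T'}(t_1)+C(T'-t_1)^{4/3}\le\Theta_p+C_\alpha R^{2\alpha}.
\]
At time $t$ we have $\Theta\ge\Theta_p-C_\alpha R^{2\alpha}$ and $G_{T'}\ge G$. On $\{|x|\le R\}$ we have $G_{T'}-G\ge c\min(1,|y|^2)$. Subtracting gives
\[
\int_{B_R}\min\Big(1,\frac{|x|^2}{T-t}\Big)e(u(t))\,dx\le C_\alpha R^{2\alpha}.
\]
With $R=2s\sqrt{T-t}$ this bounds $I$. With $R=8|x|$, parabolic $\varepsilon$-regularity gives the gradient estimate.

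The mean of $v(s)$ over $U_1$ has derivative $O(\sigma)$. It therefore converges at rate $e^{-\alpha s/2}$ to a point $q$, which lies in $N$. The supremum bound follows. Finally, the bound for $\|w\|$ follows from the inequality $\int|f|^2\le\int r^2|\nabla f|^2$ applied to $f=\zeta_1w$.
\end{proof}

\section{A monotonicity formula with logarithmic gain}\label{sec:mono}

We continue to assume \eqref{Q}, and take $q$ from Proposition \ref{prop:decay}. Fix $\beta\in(\frac25,\frac12)$ so close to $\frac12$ that $\beta(2+\gamma)>1$. This is possible because none of the exponents $\gamma$ below depends on $\beta$. Fix also $\alpha\in(\frac12+\beta,1)$. We write $\gamma'$ for positive exponents that may depend on $\alpha$ and $\beta$.

Call a time $s$ \emph{good} if $\sigma(s)\le e^{-\beta s}$, and \emph{bad} otherwise. By \eqref{eq:decay}, the bad times in $[s,\infty)$ have measure at most $Ce^{-(\alpha-2\beta)s}$. Put
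\[
\kappa=C_0e^{-\beta s},\qquad \rho=e^{-s/20},\qquad \chi=\zeta_\rho ,
\]
with $C_0$ so large that $(v(s),q)$ is $\kappa$-admissible at good times. Then $\kappa^{1/8}\le\rho\le\kappa^{1/10}$ and $O_*=O(e^{-(1+\gamma')s})$.

Let $\ell(s)$ be the least number $\ell\ge s^{-2}e^{-s/2}$ such that $E(v(s);U_r)\le\varepsilon_0$ for all $r\in[\ell,8]$. By \eqref{eq:decay}, $\ell\le Ce^{-\alpha s/2}$. So Lemma \ref{lem:neck} applies with this $\ell$ at good times.

\subsection{The functional}

Writing $\chi_r,\chi_s$ for derivatives of $\chi$, define
\begin{gather*}
X=(1-\chi)V-\chi\,rv_r=V-\chi Y,\qquad W=v_s+\tfrac12X,\qquad D=\|W\|,\\
\cN=\int\Big[\tfrac12\chi r^2e+\big(1-\chi-\tfrac12r\chi_r\big)\mu\Big]G,\qquad \cE=F-\tfrac12\cN .
\end{gather*}
Differentiation and integration by parts give, at all times,
\begin{equation}\label{eq:Nprime}
\cN'=\langle v_s,X\rangle-\tfrac12\big\langle v_s,\ r\chi_rY+\chi r^2\hT\big\rangle+\int\Big[\chi_s\big(\tfrac12r^2e-\mu\big)-\tfrac12r\chi_{rs}\mu\Big]G .
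\end{equation}
At bad times, \eqref{eq:decay} and \eqref{eq:Nprime} imply
\begin{equation}\label{eq:bad}
|F|+|\cN|+|\cN'|+\|w\|^2+|\langle v_s,V\rangle|\le Ce^{-\gamma's}\sigma^2 .
\end{equation}

\begin{lemma}\label{lem:identity}
At good times, $\cN'=\langle v_s,X\rangle+O_*$ and
\begin{equation}\label{eq:identity}
\cE'+\cE=-D^2-\tfrac\pi4|P|^2+O_*,\qquad \cE=-\tfrac12\langle W,X\rangle-\tfrac\pi4|P|^2+O_* .
\end{equation}
\end{lemma}

\begin{proof}
The derivatives of $\chi$ are supported in $\overline{U_{2\rho}}$. In the integrals of \eqref{eq:ann} below, \eqref{eq:neck} allows us to replace $G$ by $1$ and $w$ by $w_P$, with error $O(\rho\kappa^2\sL)$. For $w_P$, the circular means of $\mu$ and of $\frac12r^2e$ both equal $|P|^2/(4r^2)$. Hence, up to $O_*$,
\begin{equation}\label{eq:ann}
\int r\chi_r\mu G=-\tfrac\pi2|P|^2,\qquad \int r^2\chi_r\mu_r=\pi|P|^2,\qquad \int\chi_s\big(\tfrac12r^2e-\mu\big)G=\int r\chi_{rs}\mu G=0 .
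\end{equation}
If $\psi$ is radial, supported in $\overline{B_{2\rho}}$ and bounded by $C\rho^2$, then \eqref{eq:poho} gives $\int r\psi_rS_{rr}=O(\rho^2\kappa^2)$. Choosing $\psi_r=r\chi G$ and $\psi_r=r^2\chi_r$, we get
\begin{equation}\label{eq:stress}
\int\chi r^2S_{rr}G=O_*,\qquad \int r^3\chi_rS_{rr}=O_* .
\end{equation}
The formula for $\cN'$ follows from \eqref{eq:Nprime}, \eqref{eq:neck} and \eqref{eq:ann}.

Next, we have pointwise
\[
|X|^2=\chi r^2(e+S_{rr})+(1-\chi)|V|^2-\chi(1-\chi)|Y|^2,\qquad |V|^2=2\mu+O(|w|^4).
\]
On $\{r\ge\rho\}$ we have $|w|\le C\kappa/\rho$, by \eqref{eq:neck} and \eqref{eq:decay}. Therefore
\begin{equation}\label{eq:N}
2\cN=\|X\|^2+\tfrac\pi2|P|^2+O_* .
\end{equation}

Finally, \eqref{eq:poho} and \eqref{eq:lapmu} give
\[
\langle\hT,X\rangle+2\Theta=2\int\chi e\big(1+\tfrac14r^2\big)G+\int\chi_r(\mu_r+rS_{rr})G+\int(1-\chi)kG .
\]
The last integral is $O(\kappa^4/\rho^4)$. In the other two we insert $G=1-\frac14r^2+O(r^4)$. By \eqref{eq:ann} and \eqref{eq:stress}, the right-hand side is $2\cF_\rho-\frac\pi4|P|^2+O_*$. With \eqref{eq:Qtheta} and \eqref{eq:basic}, this yields
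\begin{equation}\label{eq:F}
F=-\tfrac12\langle v_s,X\rangle-\tfrac\pi8|P|^2+O_* .
\end{equation}
Now \eqref{eq:identity} follows from \eqref{eq:N}, \eqref{eq:F}, the formula for $\cN'$, and $F'=-\|v_s\|^2+O_*$.
\end{proof}

\begin{lemma}\label{lem:evaluate}
At good times,
\begin{align}
D^2&\ge\tfrac\pi2|P|^2+O_*,\label{eq:D}\\
\cE&=\tfrac\pi2|P|^2\ln(1/\ell)+O\big(\sqrt s\,|P|(D+\ell)+D^2+\ell^2\big)+O_*,\label{eq:Eeval}\\
\|\T\|^2&\le C\big(s|P|^2+D^2+\ell^2\big)+O_* .\label{eq:Teval}
\end{align}
\end{lemma}

\begin{proof}
We replace $w$ by $\zeta_{s/2}w$ and $G$ by the pure Gaussian, at negligible cost. Put $Z=w-X=(w-V)+\chi Y$. Use boundedness of $w$ and of the energy on $B_{8\ell}$, and sum \eqref{eq:neck} over the dyadic annuli outside it. Since $w-V$ is normal to $N$, we obtain
\begin{equation}\label{eq:Z}
\|Z\|\le C(\ell+\kappa^{1+\gamma}),\qquad \langle Z,rv_r\rangle=O(\ell^2)+O_*,\qquad |\langle Z,y_i\rangle|\le C\kappa^{1+\gamma}.
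\end{equation}
The equation for $w$ is
\begin{equation}\label{eq:weq}
(\cL+\tfrac12)w=W+\sA+\tfrac12Z+(\hT-v_s).
\end{equation}
The functions $y_1,y_2$ lie in the kernel of $\cL+\frac12$. They are orthogonal, with $\|y_i\|^2=8\pi$. Also $\langle\sA,y_i\rangle=2\pi P_i+O(\kappa^2)$. Pairing \eqref{eq:weq} with $y_i$ gives $\langle W,y_i\rangle=-2\pi P_i+O(\kappa^{1+\gamma})$. Bessel's inequality proves \eqref{eq:D}.

Let $\|f\|_*^2=\|f\|^2+\|rf\|^2+\|r\nabla f\|^2$, and let $w_P^\ell=w_P\min(1,r^2/\ell^2)$. On $B_{8\ell}$, the function $n$ is bounded and has bounded energy. Together with Lemma \ref{lem:neck} and \eqref{Q}, this gives
\[
\|\zeta_1(n-w_P^\ell)\|_*+\|n\|_{L^{3/2}(B_2)}+\|rn_r\|_{L^{3/2}(B_2)}+[n]_2\le C(\ell+\kappa^{1+\gamma}).
\]
By \eqref{eq:weq},
\[
(\cL+\tfrac12)(w-\zeta_1n)=W+\tfrac12Z+(\hT-v_s)+(1-\zeta_1)\sA-[\cL,\zeta_1]n-\tfrac12\zeta_1(n-rn_r),
\]
and $\|(1-\zeta_1)\sA\|\le C\kappa^2$ by \eqref{eq:decay}. Lemma \ref{lem:OU} therefore gives a linear function $w_1$ such that
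\begin{equation}\label{eq:split}
w=w_1+\zeta_1w_P^\ell+d,\qquad \|d\|_*\le C(D+\ell+\kappa^{1+\gamma}).
\end{equation}
Note that $\|\zeta_1w_P^\ell\|_*\le C\sqrt s\,|P|$. Since $w_1-r\partial_rw_1=0$, it follows that
\begin{equation}\label{eq:Xminus}
\|X-rv_r\|\le C\big(\sqrt s\,|P|+D+\ell+\kappa^{1+\gamma}\big).
\end{equation}
As $\T=W-\frac12(X-rv_r)+(\hT-v_s)$, this proves \eqref{eq:Teval}.

By \eqref{eq:poho}, $\langle W,rv_r\rangle=-\frac12I+\frac12\langle X,rv_r\rangle+O_*$. Combining this with \eqref{eq:identity} and \eqref{eq:Z}, we get
\[
\cE=-\tfrac12\langle W,X-rv_r\rangle+\mathcal H(w)+O(\ell^2)+O_*,\qquad
\mathcal H(f):=\frac14\int\Big(\tfrac12r^2|\nabla f|^2-f\cdot rf_r\Big)e^{-r^2/4}.
\]
The quadratic form $\mathcal H$ is bounded with respect to $\|\cdot\|_*$. Linear functions lie in its kernel. Indeed, for linear $w_1$ and any $f$, integration by parts gives
\[
\int\big(r^2\nabla w_1\cdot\nabla f-w_1\cdot rf_r-w_1\cdot f\big)e^{-r^2/4}
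=\int w_1\cdot f\Big[-\big(2-\tfrac{r^2}2\big)+\big(3-\tfrac{r^2}2\big)-1\Big]e^{-r^2/4}=0 .
\]
Direct calculation gives $\mathcal H(\zeta_1w_P^\ell)=\frac\pi2|P|^2\ln(1/\ell)+O(|P|^2)$. Now \eqref{eq:Eeval} follows from \eqref{eq:split}, \eqref{eq:Xminus} and $|P|\le C\ell$.
\end{proof}

\subsection{The logarithmic rate}

Put $\cD(s)=\int_s^\infty\|\T\|^2$. The flow \emph{has property} \eqref{K} if, at all large good times,
\begin{equation}\tag{K}\label{K}
\ell(s)^2\le C\big(s^{-1}\cD(s)+s^{-4}e^{-s}\big).
\end{equation}

\begin{proposition}\label{prop:criterion}
A local flow with properties \eqref{Q} and \eqref{K} satisfies \eqref{eq:main}.
\end{proposition}

\begin{proof}
At good times put $\cR=D^2+\frac\pi4|P|^2$ and $\bar\ell=\ell$. At bad times put $\cR=\frac12\sigma^2$ and $\bar\ell=0$. We claim that at all large times, with $\epsilon=Ce^{-(1+\gamma')s}$,
\begin{align}
\cE'+\cE&\le-\cR+\epsilon,\label{eq:i}\\
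\cE&\le\big(\tfrac s3+C\sqrt s\big)\cR+C\sqrt s\,\bar\ell^2+\epsilon,\label{eq:ii}\\
c\|\T\|^2&\le\cE+C_1(\cR+\bar\ell^2)+\epsilon .\label{eq:iii}
\end{align}
At good times these follow from Lemmas \ref{lem:identity} and \ref{lem:evaluate}, since $\cR\ge\frac{3\pi}4|P|^2+O_*$ and $\frac s3\le\ln(1/\ell)\le\frac s2+2\ln s$. At bad times they follow from \eqref{eq:basic} and \eqref{eq:bad}.

We may assume $C_1\ge2$. Put $\theta=1-1/C_1$. Eliminating $\cR$ between \eqref{eq:i} and \eqref{eq:iii} gives
\[
\cE'+\theta\cE\le-c'\|\T\|^2+\bar\ell^2+2\epsilon .
\]
Multiply by $e^{\theta s}$ and integrate over $[s,\infty)$. By \eqref{eq:decay}, used with an exponent larger than $\theta$, the integrals converge and $e^{\theta s}\cE\to0$. By \eqref{K} and Fubini's theorem,
\[
\int_s^\infty e^{\theta s'}\bar\ell^2\,ds'\le\frac Cs\int_s^\infty e^{\theta s'}\|\T\|^2\,ds'+Cs^{-4}e^{(\theta-1)s}.
\]
The first term on the right can be absorbed for large $s$. Hence, using \eqref{K} once more,
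\begin{equation}\label{eq:DE}
\cD\le C\cE+Cs^{-4}e^{-s},\qquad \bar\ell^2\le Cs^{-1}\cE+Cs^{-4}e^{-s}.
\end{equation}
Inserting this into \eqref{eq:ii}, we find $\cR\ge\omega(s)\cE-Cs^{-9/2}e^{-s}$, where $\omega(s)=3/s+O(s^{-3/2})$. So \eqref{eq:i} becomes
\[
(e^s\cE)'\le-\omega(s)\,e^s\cE+Cs^{-9/2}.
\]
The integrating factor is comparable to $s^3$, so $e^s\cE\le Cs^{-3}$. By \eqref{eq:DE}, $\ell\le Cs^{-2}e^{-s/2}$ at all large good times.

It remains to pass to arbitrary times. Given $s$, choose a good time $s'\in[s,s+Ce^{-(\alpha-2\beta)s}]$, and let $\psi=\zeta_{r_1}$ with $r_1=Ks^{-2}e^{-s/2}$. We may assume that $K$ is large. At time $s'$, \eqref{eq:neck} and \eqref{eq:decay} give $\int\psi eG\ge\Theta_p-CK^{-2}-o(1)$. The derivative of $\int\psi eG$ is $O(\sigma^2+\sigma/r_1)$. Its integral over $[s,s']$ is at most
\[
Ce^{-\alpha s}+Cs^2e^{(\frac12+\beta-\alpha)s}=o(1).
\]
Thus $E(v(s);B_{2r_1})\ge\Theta_p-CK^{-2}-o(1)$, which is \eqref{eq:main}.
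\end{proof}

\section{Scale estimates for K\"ahler targets}\label{sec:kahler}

We use the following identities from \cite[Section 2]{HLS}: $\T=2\operatorname{div}\Phi$, $S_{rr}=2\Phi_r\cdot\Psi_r$, $|S|\le C|\Phi||\Psi|$ and $v^*\omega_N=(e-|\Phi|^2)\,dy$. Here $\Phi_r=\Phi(\partial_r)$ and $\Psi_r=\Psi(\partial_r)$.

An irreducible compact Hermitian symmetric space will be given its \emph{standard embedding}. This realizes it as an adjoint orbit in a compact Lie algebra, with $\operatorname{ad}_v=J$ on $T_vN$ and $\operatorname{ad}_v=0$ on the normal space. The round $S^2\subset\R^3$ is an example. For this embedding, $JV$ is the Killing field generated by $\pm q$, so $\nabla V$ commutes with $J$. Geodesics are orbits of elements $\eta\in T_vN$, and $\xi=[\eta,v]$ has length $|\eta|$. Since $\|\operatorname{ad}_q\|\le1$, we get $\nabla^2\mu(\xi,\xi)=[\eta,v]\cdot[\eta,q]\le|\xi|^2$. In other words,
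\begin{equation}\label{eq:kpos}
k\ge0 .
\end{equation}

\subsection{Quantization and balancing}

\begin{lemma}\label{lem:QH}
A local flow into a compact K\"ahler manifold satisfying \eqref{H} has property \eqref{Q}. For an irreducible compact Hermitian symmetric target with its standard embedding, it also has property \eqref{B}.
\end{lemma}

\begin{proof}
By \eqref{H}, $|\Phi(v)|\le Ce^{-s/2}\le C\kappa$. Any admissible pair satisfies, with $r_1=\kappa^{1/3}$,
\begin{equation}\label{eq:flux}
2\pi M=\oint_{\partial B_{r_1}}v_r+O\big(r_1\kappa+\kappa^2/r_1^2\big).
\end{equation}
Now $v_r=2\Phi_r-Jv_\theta/r$, and $\oint J_qv_\theta=0$. By \eqref{eq:neck}, the flux is also $O(r_1\kappa+\kappa^2/r_1^2)$. So $|M|\le C\kappa^{4/3}$.

Let $\chi=\zeta_\rho$. Extend $v|_{B_{2\rho}}$ to a map $\hat v:S^2\to N$ of energy at most $E_0+1$, with values near $q$ outside $B_\rho$. Maps of bounded energy represent finitely many real homology classes. Hence $\int\hat v^*\omega_N$ lies in a fixed finite set $\Lambda$. Near $q$ we can write $\omega_N=d\vartheta$ with $\vartheta(\xi)=\frac12JV\cdot\xi+O(|w|^2|\xi|)$. Since $v_\theta/r=J(\Psi_r-\Phi_r)$,
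\[
\int\hat v^*\omega_N=\int\chi v^*\omega_N+\int d\chi\wedge v^*\vartheta=\int\chi e+\frac12\int\chi_r\,V\cdot(\Psi_r-\Phi_r)+O\big(\rho^2\kappa^2+\kappa^3/\rho^3\big).
\]
Subtracting this from \eqref{eq:renorm} gives
\[
\cF_\rho-\int\hat v^*\omega_N=\mathcal B+O_*,\qquad \mathcal B:=\int\chi_r\,\Phi_r\cdot(V+r\Psi_r).
\]
As $V+r\Psi_r=Y-r\Phi_r$, \eqref{eq:neck} gives $\mathcal B=O(\rho\kappa^2\sL)$. This proves \eqref{Q}.

In the symmetric case, $\nabla V\circ\Psi$ is complex linear and hence orthogonal to $\Phi$. Integration by parts gives $\int\chi\,\T\cdot V=-2\int\chi_r\,\Phi_r\cdot V+O(\rho^2\kappa^2)$. Adding \eqref{eq:poho}, we get $\int\chi\,\T\cdot Y=-2\mathcal B+O_*$, which proves \eqref{B}.
\end{proof}

\subsection{Symmetric targets}

The next result does not use \eqref{H}, and it will be applied again to the sphere.

\begin{proposition}\label{prop:symmetric}
For an irreducible compact Hermitian symmetric target with its standard embedding, \eqref{Q} and \eqref{B} imply \eqref{K}.
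\end{proposition}

\begin{proof}
\emph{Step 1. An almost conserved quantity.} Put
\[
\cV=\cN-\int\mu G=\int\Big[\chi\big(\tfrac12r^2e-\mu\big)-\tfrac12r\chi_r\mu\Big]G .
\]
At good times, \eqref{eq:stress} and integration by parts give
\[
\langle rv_r,\chi Y\rangle=\int\chi\big(r^2e+r^2S_{rr}+r\mu_r\big)G=2\cV+O_* .
\]
By Lemma \ref{lem:identity} and \eqref{B},
\[
\cV'=-\langle v_s,\chi Y\rangle+O_*=-\langle\T,\chi Y\rangle+\tfrac12\langle rv_r,\chi Y\rangle+O_*=\cV+O_* .
\]
Together with \eqref{eq:bad}, this gives $|\cV'-\cV|\le Ce^{-\gamma's}\sigma^2$ at all times. We integrate from infinity, using \eqref{eq:decay} with an exponent close to $1$. After decreasing $\gamma'$, we obtain $|\cV|\le Ce^{-(1+\gamma')s}$.

\emph{Step 2. The dipole controls the scale.} Multiply \eqref{eq:lapmu} by $\chi r^2$ and integrate. At good times this gives
\[
\int\chi r^2k=4\cV+O(|P|^2)+O_*\le C|P|^2+Ce^{-(1+\gamma')s}.
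\]
If $\ell>s^{-2}e^{-s/2}$, then $E(v;U_\ell)=\varepsilon_0$. We claim that in this case $\int\chi r^2k\ge c\ell^2$.

Otherwise, along a sequence of good times, the maps $v(\ell\,\cdot)$ have tension tending to zero in $L^2_{\rm loc}$. By \eqref{eq:kpos}, their densities $k$ tend to zero in $L^1_{\rm loc}(\R^2\setminus\{0\})$. A subsequence either converges strongly near $\overline{U_1}$ or forms a bubble at a point of $\overline{U_1}$ \cite{DT}. In both cases we obtain a nonconstant harmonic sphere with $k\equiv0$. This is impossible, because integrating \eqref{eq:lapmu} over that sphere gives $\int k=2E>0$. Thus
\begin{equation}\label{eq:ellP}
\ell^2\le C|P|^2+Cs^{-4}e^{-s}.
\end{equation}

\emph{Step 3. The speed of the dipole.} Put $\mathbf P=e^{-s/2}P$. Let $s<s'\le s+2$ be good times, corresponding to $t<t'$. Let $\Omega$ be the fixed annulus $\rho(s)^2<e^{s/2}|x|<\rho(s)$. By \eqref{eq:neck}, at each of the two times,
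\[
\int_\Omega\frac{x_i}{|x|^2}\,u\,dx=-\frac{\pi s}{20}\,\mathbf P_i+O\big(e^{-s/2}\kappa^{1+\gamma}\big).
\]
The two integrals differ by at most $C\sqrt s\int_t^{t'}\|\partial_tu\|_{L^2(\Omega)}\le Ce^{-s/2}\sqrt{s\cD(s)}$. Hence
\[
|\mathbf P(s)-\mathbf P(s')|\le Ce^{-s/2}\Big(\sqrt{\cD(s)/s}+\kappa^{1+\gamma}\Big).
\]
Sum this along good times whose gaps lie in $[1,2]$. Since $\mathbf P\to0$, we obtain $|P|^2\le C\cD/s+O_*$. With \eqref{eq:ellP}, this proves \eqref{K}.
\end{proof}

\subsection{Projective targets}

For a general metric on $\mathbb{CP}^n$, the preceding conservation law is not available. We use instead the Bochner formula and the fact that holomorphic vector fields separate points.

\begin{proposition}\label{prop:projective}
Let $N=\mathbb{CP}^n$ carry a K\"ahler metric with nonnegative holomorphic bisectional curvature. Then \eqref{H} implies \eqref{K}.
\end{proposition}

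\begin{proof}
We work in the coordinates $(x,t)$. Fix a late time $t$, and put $\delta=T-t$, $r=\ell\sqrt\delta$ and $t^*=T-\delta^{1.1}$. Then $r\le\delta^{0.95}$, and we may assume $E(u(t);U_r)=\varepsilon_0$. Put
\[
\mathsf b=\sqrt{\delta\cD(s)/s}+\delta^{41/40}.
\]
It suffices to prove $r\le C\mathsf b$.

\emph{Step 1. Transport of energy.} We argue as in \cite[Proposition 3.1]{HLS}. With $\psi=\zeta_{r/4}$, the integral $\int\psi e$ is at most $\Theta_p-\varepsilon_0+o(1)$ at time $t$, and its limit at time $T$ is at least $\Theta_p$. Its time derivative is at most $\int\langle S,\nabla(a^{-1}\nabla\psi)\rangle$. Also $\int_{B_r}|S|\le Cr$ by \eqref{H}. Hence
\begin{equation}\label{eq:transport}
r\le C\int_t^{t^*}\frac1r\int_{B_r}|\Phi||\nabla u|\,dx\,dt'+C\delta^{1.1}.
\end{equation}

\emph{Step 2. Holomorphic vector fields.} Let $\xi_1,\xi_2,\dots$ be a basis of the holomorphic vector fields on $N$. Let $\bff$ be the vector of Hermitian products of $u_{\bar z}=\Phi(\partial_1)$ with the $\xi_j(u)$. Then $|\bff|$ is comparable to $|\Phi|$. Since $\nabla_zu_{\bar z}=\frac14\T$,
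\begin{equation}\label{eq:dzf}
|\partial_z\bff|\le C\big(|\T|+|\Phi|^2\big).
\end{equation}
Given $q_1\ne q_2$ and a tangent vector $\eta$ at $q_1$, linear algebra in $\mathbb C^{n+1}$ provides a holomorphic field that equals $\eta$ at $q_1$, vanishes at $q_2$, and has norm at most $C|\eta|/|q_1-q_2|$. Taking $\eta=u_{\bar z}(x')$, we obtain
\begin{equation}\label{eq:separate}
|\Phi(x')|\,|u(x)-u(x')|\le C|\bff(x)-\bff(x')| .
\end{equation}
In particular $|\Phi||\nabla u|\le C|\nabla\bff|$, and consequently $|\nabla\Phi|\le C|\nabla\bff|+C$.

Write $\|f\|_{p,R}=R(\fint_{B_R}|f|^p)^{1/p}$. For $1<p<\infty$ and $R\le R_1/4$, the Cauchy--Pompeiu formula and the Calder\'on--Zygmund inequality give
\begin{equation}\label{eq:CZ}
\|\nabla f\|_{p,R}\le C\sum_{i\ge0,\ 2^iR\le R_1}2^{-i}\|\partial_zf\|_{p,2^iR}+C\frac R{R_1}\sup_{B_{R_1}}|f| .
\end{equation}
The same holds with $\partial_{\bar z}$. Taking $f=\bff$ and $p=2$, we get
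\begin{equation}\label{eq:gradPhi}
\|\nabla\Phi\|_{L^2(B_{2\delta^{0.6}})}\le C\|\T\|_{L^2(B_{\delta^{0.55}})}+C\delta^{0.05}.
\end{equation}

\emph{Step 3. Estimates integrated in time.} By \eqref{H} and the curvature assumption, the Bochner formula \cite[Section 2.2]{HLS} gives $\frac12(\partial_t-\Delta_g)|\Phi|^2\le-|\nabla\Phi|^2+C_2|\Phi|^2$, with norms taken in $g$. Put $f=(|\Phi|^2+\delta^2)^{1/2}$. For a suitable constant $C_3$,
\[
\cA:=C_3-(\partial_t-\Delta_g)f\ge\frac{|\nabla\Phi|^2-|\nabla f|^2}f\ge0 .
\]
In particular,
\begin{equation}\label{eq:TA}
|\T|\le C\big(|\nabla f|+\sqrt{f\cA}\big).
\end{equation}
Take a logarithmic cutoff $\psi$, equal to $1$ on $B_{\delta^{0.7}}$ and supported in $B_{\delta^{0.6}}$, with $\int(|\nabla\psi|^2+|\Delta\psi|)\le C/s$. For $t'\le t^*$ we have $\delta^{0.55}\le\sqrt{T-t'}$. So \eqref{eq:gradPhi} and the Cauchy--Schwarz inequality give $\int_t^{t^*}\!\int|\nabla\psi||\nabla f|\le C\mathsf b$. Integrating the definition of $\cA$ against $\psi$ then gives $\int_t^{t^*}\!\int\psi\cA\le C\mathsf b$.

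Extend $g$ to a closed surface, with heat kernel $\mathsf K$. The Gaussian bound for $\nabla\mathsf K$ yields
\[
\int_0^1\|\nabla\mathsf K_\tau(\cdot,x')\|_{3/2,R}\,d\tau\le C\min(1,R/|x'|).
\]
Apply Duhamel's formula on $[t,t^*]$ to
\[
(\partial_t-\Delta_g)(\psi f)=\psi(C_3-\cA)-2\nabla\psi\cdot\nabla f-f\Delta_g\psi .
\]
The initial value and the first two source terms have total mass at most $C\mathsf b$. The last term has mass at most $C\delta$ and vanishes on $B_{\delta^{0.7}}$. Hence
\[
\int_t^{t^*}\|\nabla f\|_{3/2,R}\,dt'\le C\mathsf b\qquad\text{for }R\le R_1:=\delta^{0.8}.
\]
With $r_j=2^jr$, define
\[
\mathsf a(t')=\int\psi\cA+\sum_{r_j\le R_1}2^{-j/6}\|\nabla f\|_{3/2,r_j}+\delta^{1/40}.
\]
We have shown that $\int_t^{t^*}\mathsf a\le C\mathsf b$. By \eqref{eq:transport}, it remains to prove at each fixed time that
\begin{equation}\label{eq:fixedtime}
\frac1r\int_{B_r}|\Phi||\nabla u|\le C\mathsf a .
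\end{equation}

\emph{Step 4. The estimate at a fixed time.} Let $\phi=\fint_{B_r}f$. The Sobolev--Poincar\'e inequality, summed over scales, gives
\[
\Big(\fint_{B_{r_j}}f^6\Big)^{1/6}\le C\big(\phi+2^{j/6}\mathsf a\big).
\]
By \eqref{eq:TA} and H\"older's inequality, $\|\T\|_{3/2,r_j}\le C2^{j/6}(\mathsf a+\sqrt{\mathsf a\phi})$. Note that $r_j/R_1\le2^{j/6}(r/R_1)^{1/6}\le2^{j/6}\mathsf a$. So \eqref{eq:dzf} and \eqref{eq:CZ} give
\[
\|\nabla\bff\|_{3/2,r_j}\le C2^{j/6}\big(\mathsf a+\sqrt{\mathsf a\phi}\big)\qquad(r_j\le R_1/4).
\]
Put $\tau=\sqrt{\mathsf a/\phi}$. If $\tau$ exceeds a small fixed constant, then \eqref{eq:fixedtime} follows from $|\Phi||\nabla u|\le C|\nabla\bff|$.

Otherwise $\|\nabla\bff\|_{3/2,r_j}\le C2^{j/6}\tau\phi$. Choose $x'\in B_r$ at which $\bff$ is within $C\tau\phi$ of its mean over $B_r$. Then $|\Phi(x')|\ge c\phi$. By the Sobolev--Poincar\'e inequality and \eqref{eq:separate},
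\[
\fint_{B_{r_j}}|u-u(x')|^6\le C2^j\tau^6 .
\]
Let $\Xi:N\to\mathbb C^n$ be smooth and equal to a holomorphic chart on the ball of fixed radius $c_0$ about $u(x')$, with bounds independent of the center. Let $\Omega=\{|u-u(x')|\ge c_0\}$. Then
\[
|\partial_{\bar z}\Xi(u)|\le C+C|\nabla u|\mathbf 1_\Omega,\qquad |\nabla u|\le C|\nabla\Xi(u)|+|\nabla u|\mathbf 1_\Omega .
\]
By H\"older's inequality and the energy bound,
\[
\big\||\nabla u|\mathbf 1_\Omega\big\|_{6/5,r_j}\le C\big(|\Omega\cap B_{r_j}|/r_j^2\big)^{1/3}\le C2^{j/3}\tau^2 .
\]
Applying \eqref{eq:CZ} to $\Xi(u)$, with outer radius $R_1/4$, gives $\|\nabla u\|_{6/5,r}\le C(\tau^2+\delta^{0.15})$. Since $\phi$ is bounded,
\[
\frac1r\int_{B_r}|\Phi||\nabla u|\le C\Big(\fint_{B_r}f^6\Big)^{1/6}\|\nabla u\|_{6/5,r}\le C\phi\,(\tau^2+\delta^{0.15})\le C\mathsf a .
\]
This is \eqref{eq:fixedtime}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:kahler}}

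\begin{proof}
By Mok's uniformization theorem \cite{Mok}, the universal cover of $N$ is isometrically biholomorphic to a product of factors of three kinds: a Euclidean space $\mathbb C^k$, projective spaces with K\"ahler metrics of nonnegative holomorphic bisectional curvature, and irreducible compact Hermitian symmetric spaces with their canonical metrics.

Lift $u$ to this cover. Each component is a local flow satisfying \eqref{H}. The Euclidean component solves the linear heat equation with bounded energy, so it is smooth near $p$ up to time $T$. Each compact component has property \eqref{Q} by Lemma \ref{lem:QH}. It has property \eqref{K} by Proposition \ref{prop:projective}, or by Lemma \ref{lem:QH} and Proposition \ref{prop:symmetric}. Proposition \ref{prop:criterion} gives \eqref{eq:main} for each component, and summing gives \eqref{eq:main} for $u$.

To deduce \eqref{eq:rate}, let $R$ be so small that the limit energy measure of $\overline{B_R(p)}\setminus\{p\}$ is less than $\varepsilon/2$. Take $K$ with $CK^{-2}<\varepsilon/2$. Then $E(u(t);B_R(p)\setminus B_{K\lambda_*}(p))<\varepsilon$ for $t$ close to $T$, so $\lambda_{\varepsilon,R,p}\le2K\lambda_*$.
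\end{proof}

\section{A \L ojasiewicz inequality and flows into the sphere}\label{sec:sphere}

\subsection{Proof of Theorem \ref{thm:loj}}

\begin{proof}
Here all quantities refer to the round metric on the domain. Let $\eta>0$ be an upper bound for $\|\T\|_{L^2}$. We may assume that $\eta$ is small. Topping's estimate for the Hopf differential \cite[Lemma 2.5]{TopA} (see also \cite[Section 3]{W1}) states that $\||\Phi||\Psi|\|_{L^{3/2}}\le C\eta$. Put $\mathsf m=\min(|\Phi|,|\Psi|)^2+\eta^2$. For measurable $\Omega\subset S^2$, it follows that
\begin{equation}\label{eq:mixed}
\int_\Omega\mathsf m\le C\eta|\Omega|^{1/3}+C\eta^2 .
\end{equation}

\emph{Step 1. Logarithms of the energy densities.} Let $\psi$ be $\Psi$ or $\Phi$. It is a section of a Hermitian line bundle with a unitary connection of curvature $O(1+e)$. For the appropriate complex structure on this bundle, $\mathsf t=\nabla_1\psi+i\nabla_2\psi$ satisfies $|\mathsf t|\le C|\T|$ in an oriented orthonormal frame. Put $\Pi=|\psi|^2+\eta^2$, and consider the one-form $\mathsf j=(i\psi)\cdot\nabla\psi$. Direct calculation gives
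\[
\tfrac12\nabla\ln\Pi=\frac{(\mathsf j_2,-\mathsf j_1)}\Pi+Z,\qquad |Z|\le\frac{|\mathsf t|}\eta,
\]
and
\[
\nu:=*d(\mathsf j/\Pi)=\frac{2\eta^2}{\Pi^2}\,(i\nabla_1\psi)\cdot\nabla_2\psi+O(1+e)\ge-\frac{|\mathsf t|^2}{2\eta^2}-C(1+e).
\]
The last step uses $4(i\nabla_1\psi)\cdot\nabla_2\psi=|\nabla_1\psi-i\nabla_2\psi|^2-|\mathsf t|^2$. Since $\int\nu=0$, we conclude that
\begin{equation}\label{eq:logeq}
\tfrac12\Delta\ln\Pi=\nu+\operatorname{div}Z,\qquad \|\nu\|_{L^1}+\|Z\|_{L^2}\le C .
\end{equation}

Write $\varphi_+=\frac12\ln(|\Psi|^2+\eta^2)$ and $\varphi_-=\frac12\ln(|\Phi|^2+\eta^2)$, with means $\bar\varphi_\pm$, and let $f=\varphi_+-\varphi_-$. Then
\begin{equation}\label{eq:expint}
\int\exp\big(c|\varphi_\pm-\bar\varphi_\pm|\big)\le C,\qquad \int_{\{|f|<1\}}|\nabla f|^2\le C .
\end{equation}
The first bound follows from the Brezis--Merle inequality \cite{BM} for the potential of $\nu$, and from Trudinger's inequality for the potential of $\operatorname{div}Z$. The second follows by testing the equation for $f$ with its truncation at $\pm1$.

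\emph{Step 2. Counting preimages.} Let $U$ be the complement of a small closed cap in the target, to be specified in Case 2 below. We have $e\le C\mathsf m$ on $\{|f|<1\}$. By the coarea formula and \eqref{eq:expint}, there is a regular value $c_1\in(-1,1)$ of $f$ such that, for both $O=S^2$ and $O=U$,
\[
\int_{\{f=c_1\}\cap v^{-1}(O)}|dv|\le C\Big(\int_{v^{-1}(O)}\mathsf m\Big)^{1/2}.
\]
For almost every $\xi$ in the target, put
\[
d(\xi)=\deg(v,\{f>c_1\},\xi)-\deg(v,\{f<c_1\},\xi).
\]
This is an integer-valued BV function. By Stokes' theorem, its variation in $O$ is at most twice the preceding line integral. The BV Sobolev--Poincar\'e inequality holds on $U$ with a constant independent of the cap, by reflection across its boundary. Taking for $n_O$ an integer median of $d$ on $O$, we obtain
\[
\int_O|d-n_O|\le\int_O|d-n_O|^2\le C\int_{v^{-1}(O)}\mathsf m .
\]
Both right-hand sides are $O(\eta)$, so $n_U=n_{S^2}=:n$.

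The Jacobian of $v$ is $\frac12(|\Psi|^2-|\Phi|^2)$. Multiplied by $\operatorname{sign}(f-c_1)$, it differs from $e$ by at most $C\mathsf m$. Hence every bounded function $\phi$ on the target satisfies
\begin{equation}\label{eq:equi}
\Big|\int\phi(v)e-n\int\phi\Big|\le C\sup|\phi|\int_{v^{-1}(U)}\mathsf m+C\sup_{S^2\setminus U}|\phi|\int\mathsf m .
\end{equation}

\emph{Case 1: $\max\bar\varphi_\pm\ge\frac14\ln\eta$.} By \eqref{eq:expint}, $\max(|\Phi|,|\Psi|)\ge\frac12\eta^{3/8}$ outside a set of measure $C\eta^{c/8}$. Outside this set, $\mathsf m\le C\eta^{-3/8}(|\Phi||\Psi|)^{3/2}+\eta^2$. With \eqref{eq:mixed}, we get
\[
\int\mathsf m\le C\big(\eta^{9/8}+\eta^{1+c/24}\big).
\]
Apply \eqref{eq:equi}, with any cap, to $\phi=1$ and to the coordinate functions. This gives the theorem.

\emph{Case 2: $\max\bar\varphi_\pm<\frac14\ln\eta$.} By \eqref{eq:expint}, $|dv|\le2\eta^{1/8}$ outside a set of measure $C\eta^{c/8}$. The energy bound then gives $\|dv\|_{L^1}\le C\eta^\theta$ for some $\theta\in(0,1)$. So $\|v-q\|_{L^2}\le C\eta^\theta$ for some $q\in S^2$. We have $\T\cdot v=0$, $\int v\times\T=0$ and $\int\T=2\int ev$. Therefore
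\[
2\Big|\int ev\Big|\le\Big|\int(q-v)\cdot\T\Big|+\Big|\int(q-v)\times\T\Big|\le C\eta^{1+\theta}.
\]
Take $U=\{|\xi-q|>\eta^{\theta/2}\}$, so that $|v^{-1}(U)|\le C\eta^\theta$. The function $\phi(\xi)=1-q\cdot\xi$ is at most $\eta^\theta$ off $U$. By \eqref{eq:mixed} and \eqref{eq:equi},
\[
E(v)-q\cdot\int ev=4\pi n+O(\eta^{1+\theta/3}).
\]
This completes the proof.
\end{proof}

\subsection{Localization of the inequality}

\begin{proposition}\label{prop:QS2}
Every local flow into $S^2\subset\R^3$ has properties \eqref{Q} and \eqref{B}.
\end{proposition}

\begin{proof}
Let $(v,q)$ be $\kappa$-admissible. We have $v_r=(v\times v_r)\times v$ and $\oint_{\partial B_r}v\times v_r=\int_{B_r}v\times\T$. Together with \eqref{eq:flux}, these give $|M|\le C\kappa^{4/3}$. For the sphere $k=2\mu e$. By \eqref{eq:renorm} and \eqref{eq:neck}, it therefore suffices to prove \eqref{B} and
\begin{equation}\label{eq:goal}
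\dist\Big(\int_{B_{1/4}}\mu e,\ 4\pi\mathbb Z\Big)=O_* .
\end{equation}
Let $\gamma_0$ be the exponent of Theorem \ref{thm:loj} for the energy bound $E_0+1$. Fix $\theta\in(0,\frac12)$ with $(2-\theta)(1+\gamma_0)>2$, and put $R=\kappa^{1-\theta}$. We shall extend $v|_{B_R}$ to the sphere with little additional tension.

\emph{Step 1. The equation on the neck.} On $\{R/4<|y|<1\}$, represent $v$ by the stereographic coordinate $\omega$ that vanishes at $q$. Then $[\omega]_r\le C\kappa/r$. In this coordinate,
\[
V=\omega,\qquad \T=\Delta\omega-\frac{8\bar\omega\,\omega_z\omega_{\bar z}}{1+|\omega|^2}.
\]
The Hopf differential $v_z\cdot v_z$ has modulus comparable to $|\omega_z\omega_{\bar z}|$. Its $\bar z$-derivative is $\frac12\T\cdot v_z$, whose norm is $O(\kappa)$ in $L^1(B_2)$ and $O(\kappa r^{-1/2})$ in $L^{4/3}(U_r)$ for $r\ge R/4$. The Cauchy--Pompeiu formula gives
\begin{equation}\label{eq:hopfneck}
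\|\omega_z\omega_{\bar z}\|_{L^2(U_r)}\le C\kappa\qquad(R/2\le r\le1).
\end{equation}
Thus $\Delta\omega$ has $L^2$ norm $O(\kappa)$ on the annulus. Subtract its Newtonian potential and expand the remainder in Fourier series. This gives, on $\{R/2<|y|<1/2\}$,
\[
\omega=H+b\ln|y|+f,\qquad |b|+\|f\|_{W^{2,2}(B_{1/2})}\le C\kappa .
\]
Here $H$ is harmonic on $\{|y|>R/2\}$, with $|H|\le C\kappa/|y|$. If $\bar f$ is the mean of $f$ on $B_R$, then $[f-\bar f]_r\le C\kappa r\sL$ for $R\le r\le1/2$.

\emph{Step 2. The extension.} Let $\tilde v=v$ on $B_R$. Outside $B_R$, define $\tilde v$ by the coordinate
\[
\tilde\omega=H+b\ln R+\bar f+\zeta_R\big(b\ln(|y|/R)+f-\bar f\big).
\]
This is a smooth map on $\R^2\cup\{\infty\}$, of energy at most $E_0+1$. We have $|\tilde\omega|\le C\kappa^\theta$ and $[\tilde\omega-\omega]_r\le C(|b|+R\kappa\sL)$ for $2R\le r\le4R$.

Put $\mathsf e=\kappa\sL+\kappa^\theta|b|/R$. By \eqref{eq:hopfneck} and the $L^4$ bounds for the gradients, $\tilde\omega_z\tilde\omega_{\bar z}$ has $L^2$ norm $O(\mathsf e)$ on $B_{4R}\setminus B_R$. Outside $B_{2R}$ its modulus is that of $H_z\overline{H_{\bar z}}$, which is holomorphic and $O(|y|^{-4})$. Hence
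\[
\big\|\T(\tilde\omega)-b\,\Delta\big(\zeta_R\ln(|y|/R)\big)\big\|_{L^2(U_r)}\le C\mathsf e\,(R/r)^3\qquad(r\ge2R).
\]
Now $\int\tilde v\times\T(\tilde v)=0$, whereas $\Delta(\zeta_R\ln(|y|/R))$ has integral $-2\pi$ over $\{|y|>R\}$. It follows that $|b|\le C(R\kappa+R\mathsf e+\kappa^\theta|b|)$, so $|b|\le CR\kappa\sL$. Consequently
\begin{equation}\label{eq:glue}
\|\T(\tilde v)\|_{L^2(U_r)}\le C\kappa\sL(R/r)^3\quad(r\ge2R),\qquad [\tilde\omega-\omega]_r\le C\kappa r\sL\quad(2R\le r\le\tfrac12).
\end{equation}

\emph{Step 3. Conclusion.} In the round metric $4R^2(R^2+|y|^2)^{-2}|dy|^2$, the tension of $\tilde v$ has $L^2$ norm $O(R\kappa\sL)$. By Theorem \ref{thm:loj} and the choice of $\theta$,
\begin{equation}\label{eq:applied}
\dist\Big(\int\mu(\tilde v)e(\tilde v),4\pi\mathbb Z\Big)=O_*,\qquad \int\T(\tilde v)\cdot V(\tilde v)=-2q\cdot\int e(\tilde v)\tilde v=O_* .
\end{equation}
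The density $\mu e$ is of fourth order in $\omega$. By \eqref{eq:glue}, its integrals for $v$ and $\tilde v$ over $B_{1/4}$ differ by at most
\[
C\sum_{r\ge R\text{ dyadic}}(\kappa\sL/r)^3\,\kappa r\sL\le C\kappa^{2+2\theta}\sL^4 .
\]
The integral for $\tilde v$ outside $B_{1/4}$ is $O(\kappa^4\sL^2)$. This proves \eqref{eq:goal}.

The Pohozaev identity gives $\int\T(\tilde v)\cdot r\tilde v_r=0$. So $\int\T(\tilde v)\cdot Y(\tilde v)=O_*$ by \eqref{eq:applied}. Outside $B_R$, the field $Y(\tilde v)$ is represented by $\tilde\omega+r\tilde\omega_r$. By \eqref{eq:neck} and \eqref{eq:glue}, its quadratic mean over $B_{4R}\setminus B_R$ is $O(\kappa^{4\theta/3})$. It is bounded and harmonic outside $B_{2R}$, so it is $O(\kappa^{4\theta/3})$ pointwise outside $B_{3R}$. The region $\{|y|>R\}$ therefore contributes $O(R\kappa\sL\,\kappa^{4\theta/3})=O_*$, and we obtain $\int_{B_R}\T\cdot Y=O_*$. Finally, \eqref{eq:neck} gives
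\[
\int_{B_{2\rho}\setminus B_R}|\T||Y|\le C\kappa\big(\kappa^{4/3}R^{-1/3}+\rho\kappa\sL\big)=O_* .
\]
This proves \eqref{B}.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:sphere} and Corollary \ref{cor:holder}}

\begin{proof}
Proposition \ref{prop:QS2} gives \eqref{Q} and \eqref{B}, and Proposition \ref{prop:symmetric} gives \eqref{K}. So \eqref{eq:main} follows from Proposition \ref{prop:criterion}, and \eqref{eq:rate} follows as in the proof of Theorem \ref{thm:kahler}. Letting $t\uparrow T$ in the gradient estimate of Proposition \ref{prop:decay} gives $|\nabla u_T|\le C_\alpha|x|^{\alpha-1}$ near $p$. This proves the corollary.
\end{proof}

\appendix
\section{Elliptic estimates on the neck and in Gaussian space}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:neck}]
Put $m(r)=\|\nabla v\|_{L^2(U_r)}$. Sums run over dyadic radii at most $8$. By \eqref{eq:epsreg}, $[w]_r\le C\kappa$ for $1\le r\le4$. By \eqref{eq:epsreg} and the Sobolev inequality,
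\begin{equation}\label{eq:AL2}
r\|\sA\|_{L^2(U_r)}\le C\big(m(r/2)+m(r)+m(2r)+r\kappa\big)^2\qquad(2\ell\le r\le4).
\end{equation}
Since $2\pi M=\oint_{\partial B_4}v_r-\int_{B_4}\T$, we have $|M|\le C\kappa$. Also $\int_{B_4}|y||\sA|\le C\kappa$ by the Cauchy--Schwarz inequality. Hence $|n|\le C\kappa$ on $U_4$. As $\Delta(w-n)=\T$ on $B_4$, it follows that $\|w-n\|_{W^{2,2}(B_2)}\le C\kappa$.

Consider the kernels
\[
K_1=\ln|y-y'|-\ln|y|,\qquad K_2=K_1+\frac{y\cdot y'}{|y|^2}.
\]
Integrated against $\sA/2\pi$, they give $n-M\ln|y|$ and $n-M\ln|y|-w_P$. Let $y\in U_r$ and $y'\in U_{r'}$, with $r'\le r/4$ or $r'\ge4r$. Then
\[
r|\nabla_yK_1|\le C\min\Big(\frac{r'}r,1\Big),\qquad \sum_{j=0}^2r^j|\nabla_y^jK_2|\le C\min\Big(\frac{r'^2}{r^2},\frac{r'}r\Big).
\]
On the neighboring annuli we use \eqref{eq:AL2} and the $W^{2,2}$ estimate for the Newtonian potential.

The kernel $K_1$ gives, for $8\ell\le r\le2$,
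\[
m(r)\le C\kappa+C\ell/r+C_N\sum_{r'\ge\ell}\min(r'/r,1)\,m(r')^2,
\]
where $C_N$ depends only on $N$. Let $\Gamma=\sup_{\ell\le r\le8}(r/\ell)^{2/3}m(r)$. We have $m(r')\le\sqrt{2\varepsilon_0}$ for $r'\ge\ell$, and $\kappa\le\ell^{2/3}$. The radii $r\le8\ell$ and $r\ge2$ contribute a bounded amount to $\Gamma$. Thus $\Gamma\le C+C_N'\sqrt{\varepsilon_0}\,\Gamma$. For small $\varepsilon_0$ we obtain $m(r)\le C(\ell/r)^{2/3}$.

Consequently $|P|\le C\sum r'm(r')^2\le C\ell$. The kernel $K_2$ gives
\[
\big[n-M\ln|y|-w_P\big]_r\le C\frac{\ell^2}{r^2}+C\sum_{r'\ge\ell}\min\Big(\frac{r'^2}{r^2},\frac{r'}r\Big)\Big(\frac\ell{r'}\Big)^{4/3}\le C\Big(\frac\ell r\Big)^{4/3}.\qedhere
\]
\end{proof}

In the last lemma, $\|\cdot\|$ is the norm of $L^2(e^{-r^2/4}dy)$, and $\|\cdot\|_*$ is as in the proof of Lemma \ref{lem:evaluate}.

\begin{lemma}\label{lem:OU}
Let $d\in W^{1,2}(\R^2)$ have compact support. Suppose $(\cL+\frac12)d=f_1+f_2$, where $f_2$ is supported in $\overline{B_2}$. Then there is a linear function $d_1$ such that
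\[
\|d-d_1\|_*\le C\big(\|f_1\|+\|f_2\|_{L^{3/2}}\big).
\]
\end{lemma}

\begin{proof}
The Newtonian potential of $f_2$ has $W^{1,2}(B_4)$ norm at most $C\|f_2\|_{L^{3/2}}$. Subtracting its product with $\zeta_2$ reduces us to the case $f_2=0$. The spectrum of $-\cL$ is $\{0,\frac12,1,\dots\}$, and the eigenspace of $\frac12$ consists of the linear functions. If $d_1$ is the projection of $d$ onto this space, then $\|d-d_1\|+\|\cL(d-d_1)\|\le C\|f_1\|$. The lemma follows from the standard Gaussian inequalities
\[
\|\nabla f\|+\|\nabla^2f\|\le C\|\cL f\|,\qquad \|rf\|\le C\big(\|f\|+\|\nabla f\|\big).\qedhere
\]
\end{proof}

\end{document}
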